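# The tautological ring of $M_g$ beyond the stable range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the tautological ring of the moduli space of curves $M_g$ in all degrees $d\le(2g-3)/5$, for every genus, both in Chow and in cohomology. In this range the Faber–Zagier relations are linearly independent and complete, and the socle pairing detects every nonzero class. We prove in all degrees that the Faber–Zagier relations follow from Morita's symplectic relations, so Morita's completeness conjecture for closed surfaces holds in the same range. We also show that $\dim R^d(M_g)$ is asymptotic to the number of partitions of $d$ for all $d\le g/2-\sqrt g\log g$.

## 1. Introduction

Let $g\ge2$, and let $S=\mathbb Q[\kappa_1,\kappa_2,\dots]$ with $\deg\kappa_k=k$. Write $R^*(M_g)$ for the image of $S$ in the rational Chow ring of $M_g$, and $RH^*(M_g)$ for its image in rational cohomology, with the grading of $S$. The central problem is to find the relations. Three answers have been proposed.

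1. Faber [Fa1] conjectured that the relations in degree $d$ are the kernel of the pairing $S_d\times S_{g-2-d}\to R^{g-2}(M_g)\cong\mathbb Q$.
2. Faber and Zagier found an explicit family of relations. Pandharipande and Pixton [PP] proved these relations and conjectured that they are complete.
3. Morita [Mo2, Theorem 6.3 and Conjecture 6.5] obtained relations from the degeneration of symplectic invariant tensors, and conjectured that they are complete in cohomology.

**Previous results.** Faber verified the first two conjectures by computer for $g\le23$. Pixton [Pi2] recently showed, also by computer, that for $g=25$ the first is false and the second is true. Rank computations settle particular degrees in finitely many other genera [LX3, Pi1, Pi2].

For general $g$, the known results concern the two ends of the ring.

- There are no relations in degrees $d\le g/3$. This follows from the stable independence of the $\kappa$ classes, due to Miller and Morita, and from Harer stability in Boldsen's form [Bo].
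- The classes $\kappa_1,\dots,\kappa_{\lfloor g/3\rfloor}$ generate the ring [Mo1, Io].
- The ring is one-dimensional in degree $g-2$ and vanishes above it [Lo, Fa2].

There are also upper bounds for the dimensions [PPZ]. To my knowledge, the ring had not been determined in any interval of degrees between $g/3$ and $g-2$ whose length grows with $g$.

**New results.** Let $p(n)$ be the number of partitions of $n$. Let $a(n)$ be the number with no part equal to $5,8,11,\dots$, and put $a(n)=0$ for $n<0$.

**Theorem A.** *Let $0\le d\le(2g-3)/5$. For $P\in S_d$ the following are equivalent.*

- (a) *$P$ is a linear combination of Faber–Zagier relations.*
- (b) *$P$ is a linear combination of Morita's relations.*
- (c) *$P=0$ in the Chow ring of $M_g$.*
- (d) *$P=0$ in $H^{2d}(M_g;\mathbb Q)$.*
- (e) *$PQ=0$ in $R^{g-2}(M_g)$ for every $Q\in S_{g-2-d}$.*

*The Faber–Zagier relations of degree $d$ are linearly independent, and*
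$$\dim R^d(M_g)=\dim RH^d(M_g)=p(d)-a(3d-g-1).$$

Thus all three conjectural descriptions of the relations are correct in this range. Faber predicted that the number of relations depends only on $3d-g-1$ whenever $2d\le g-2$. The formula for that number was conjectured by Faber and Zagier; see [Fa1, LX2, Pi1].

**Theorem B.** *For $0\le d\le(g-2)/2$, the rank of the pairing $S_d\times S_{g-2-d}\to\mathbb Q$ is at least the number of partitions of $d$ with at most $g-2-2d$ parts. Consequently, as $g\to\infty$,*
$$\dim R^d(M_g)\sim\dim RH^d(M_g)\sim p(d)\qquad\text{uniformly for }\ d\le g/2-\sqrt g\log g.$$

**Theorem C.** *For every $g\ge2$ and in every degree, each Faber–Zagier relation is a linear combination of Morita's relations.*

Together with the results of Faber and Pixton, Theorem C also proves Morita's conjecture for closed surfaces in all degrees when $g\le23$ or $g=25$. We do not prove completeness for general $g$ beyond the range of Theorem A, and we do not treat marked points.

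**Method.** We regard linear functionals on $S_d$ as polynomial functions of a power series $\phi$. The Faber–Zagier relations are then derivatives at the Airy series. In §3 we construct coordinates in which the socle pairing visibly produces a large ideal. Its zero scheme is a thickening of the curve of rescaled Airy series (§4). This thickening has one unwanted direction in each weight $2,5,8,\dots$. In §5 we show that these directions are incompatible with rescaling, which allows us to remove them. A residue computation (§6) then accounts for the parity condition in the Faber–Zagier relations. Theorem C is proved in §7.

## 2. The dual picture

We write $(a)_n=a(a+1)\cdots(a+n-1)$. A partition $\lambda$ has size $|\lambda|$, length $\ell(\lambda)$ and *index* $\operatorname{ind}\lambda=|\lambda|-\ell(\lambda)$. A symbol such as $y_\lambda$ means $\prod_k y_{\lambda_k}$.

Let $X=\mathbb Q[\phi_1,\phi_2,\dots]$ with $\deg\phi_k=k$, and let $\hat X=\prod_dX_d$. Write $[F]_d$ for the degree $d$ part of $F\in\hat X$. Put $\phi(z)=1+\sum_{k\ge1}\phi_kz^k$.

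If $F\in X$ and $\psi$ is a power series with invertible constant term, $F(\psi)$ means the value of $F$ at $\phi=\psi/\psi(0)$. We put $\psi^x(z)=\psi(xz)$. For $F\in\hat X$ we then have $F(\psi^x)=\sum_dx^d[F]_d(\psi)$.

Define
$$\Omega(\phi)=\exp\Big(-\sum_{k\ge1}\kappa_k\,[z^k]\log\phi(z)\Big)=\sum_d\Omega_d,\qquad\Omega_d\in S_d\otimes X_d.$$
The coefficients of $\log\phi$ freely generate $X$, so $\Omega_d$ identifies $X_d$ with the dual of $S_d$.

**The Faber–Zagier relations.** Put
$$A_0=\sum_{k\ge0}\frac{(1/2)_{3k}}{(2k)!}z^k,\qquad A_1=\sum_{k\ge0}\frac{6k+1}{6k-1}\frac{(1/2)_{3k}}{(2k)!}z^k,\qquad A_{w+3}=zA_w.$$
Take variables $p_w$ of *weight* $w$, for $w\ge1$ with $w\not\equiv2\pmod3$, and put $\Psi=A_0+\sum p_wA_w$. By [PP, Theorem 1], the polynomial
$$\mathrm{FZ}_{d,\mu}=[p_\mu]\ \Psi(0)^{2-2g}\,\Omega_d(\Psi)$$
vanishes in the Chow ring whenever
$$|\mu|\le3d-g-1,\qquad|\mu|\equiv3d-g-1\pmod2.\tag{2.1}$$
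Our variable $z$ is $64t$ in the notation of [PP]. Adjoining parts equal to $2$ shows that there are $a(3d-g-1)$ such partitions $\mu$.

**The socle pairing.** The class $\kappa_{g-2}$ is nonzero in Chow and in cohomology ([Fa2]; see the appendix of [PZ] for cohomology). For positive integers with $k_1+\dots+k_n=g-2$, Faber's intersection formula [GP, Gi, LX1] states that
$$\sum_{\gamma\in\mathfrak S_n}\ \prod_{\text{cycles }c\text{ of }\gamma}\kappa_{\sum_{j\in c}k_j}=\frac{(2g-3+n)!\,(2g-1)!!}{(2g-1)!\prod_j(2k_j+1)!!}\,\kappa_{g-2}.\tag{2.2}$$

For a series $\psi=\sum\psi_jz^j$, define the linear expressions
$$L_k(\psi)=\sum_{j\ge0}\frac{\psi_j}{(3/2)_{j+k}}.$$
Write $L_k=L_k(\phi)\in\hat X$. Let $\Lambda=\mathbb Q[u_1,u_2,\dots]$ with $\deg u_k=k$, and put $u_0=1$. We map $\Lambda$ to $\hat X$ by $u_k\mapsto L_k/L_0$, using the same name for an element and its image. This map does not respect the gradings.

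Let $d+e=g-2$, and let $G_d\subset X_d=S_d^*$ be the image of $S_e$ under the socle pairing.

**Lemma 2.1.** $G_d=\{[QL_0^{2-2g}]_d:Q\in\Lambda_e\}$.

*Proof.* Expand $\Omega(\phi)$ in powers of $1-\phi$ by the exponential formula for permutations, and apply (2.2). We find that the socle evaluation of $\Omega_{g-2}(\phi)$ is a nonzero constant times $[L_0^{2-2g}]_{g-2}$.

For a second series $\psi$ with $\psi_0=1$, we have $\Omega(\phi)\Omega(\psi)=\Omega(\phi\psi)$ and $L_0(\phi\psi)=\sum_k\psi_kL_k$. The coefficients of the monomials $\psi_\lambda$ in $\Omega_e(\psi)$ form a basis of $S_e$. The coefficient of $\psi_\lambda$ in $(\sum\psi_kL_k)^{2-2g}$ is a nonzero multiple of $u_\lambda L_0^{2-2g}$. ∎

## 3. Coordinates adapted to the pairing

Define
$$C(v)=\sum_{k\ge0}\frac{(1/2)_{2k}}{k!}u_kv^k,\qquad\xi=vC(v)^4,\qquad C(v)^2=1+\sum_{j\ge0}Y_j\,\xi^{j+1}.$$
This defines polynomials $Y_j\in\Lambda_{j+1}$. Formally, it is the passage from moments to free cumulants. Lagrange inversion, applied in the two directions, gives
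$$u_k=\frac{k!}{(3/2)_{2k}}[\xi^k]\Big(1+\sum_jY_j\xi^{j+1}\Big)^{2k+1/2},\tag{3.1}$$
$$[\xi^n]C^b=\frac b{b-4n}[v^n]C^{b-4n}\qquad(b=1,2).\tag{3.2}$$
The equations (3.1) determine the $Y_j$ recursively.

**Proposition 3.1.** *In $\hat X$ we have $Y_j=y_j+(\text{terms of degree}>j)$, where $y_j\in X_j$ and $y_0=1$. The elements $y_1,y_2,\dots$ freely generate $X$.*

*Proof.* The coefficient of $\phi_n$ in $L_0C(v)$ is ${}_2F_1(\frac14,\frac34;n+\frac32;4v)/(3/2)_n$. Put $v=\omega/(1+\omega)^2$. The classical quadratic transformation
$${}_2F_1\big(\tfrac a2,\tfrac{a+1}2;a-b+1;4v\big)=(1+\omega)^a\,{}_2F_1(a,b;a-b+1;\omega),$$
with $a=\frac12$ and $b=-n$, gives $C(v)=(1+\omega)^{1/2}B(\omega)$, where
$$B(\omega)=\frac1{L_0}\sum_{n\ge0}\frac{\phi_n}{(3/2)_n}\,{}_2F_1\big(\tfrac12,-n;n+\tfrac32;\omega\big).$$
The last hypergeometric function is a polynomial of degree exactly $n$. Hence $[\omega^n]B$ is a nonzero multiple of $\phi_n$ plus terms of higher degree.

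Changing variables in the residue (3.2) gives
$$Y_j=-\frac1{2j+1}[v^{j+1}]C^{-4j-2}=\frac1{2j+1}\big([\omega^j]-[\omega^{j+1}]\big)B^{-4j-2}.$$
So $Y_j$ starts in degree $j$, and $y_0=1$. For $j\ge1$, the coefficient of $\phi_j$ in $y_j$ is nonzero. ∎

It follows that $\hat X=\mathbb Q[[Y_1,Y_2,\dots]]$. Put
$$i=2d-e=3d-g+2.$$
Let $\mathcal J\subset\hat X$ be the closed span of the monomials $Y_\lambda$ with $\operatorname{ind}\lambda\ge i$. It is an ideal. Put
$$I_d=\{[F]_d:F\in\mathcal J\}.$$

**Proposition 3.2.** $I_d\subset G_d$.

*Proof.* Suppose $|\lambda|\le d$ and $\operatorname{ind}\lambda\ge i$. Then $|\lambda|+\ell(\lambda)=2|\lambda|-\operatorname{ind}\lambda\le e$, so
$$Q_\lambda=Y_0^{\,e-|\lambda|-\ell(\lambda)}Y_\lambda\in\Lambda_e.$$
Both $Y_0$ and $L_0$ have constant term $1$. Hence $Q_\lambda L_0^{2-2g}$ equals $Y_\lambda$ plus an element of $\mathcal J$ that starts in a higher degree. By triangularity, these elements span $\mathcal J$ modulo terms of degree $>d$. Now apply Lemma 2.1. ∎

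*Proof of Theorem B.* If $|\lambda|=d$ and $\ell(\lambda)\le g-2-2d$, then $\operatorname{ind}\lambda\ge i$. So $y_\lambda=[Y_\lambda]_d$ lies in $G_d$. These elements are linearly independent, and
$$\dim G_d\le\dim RH^d(M_g)\le\dim R^d(M_g)\le p(d).$$
By Erdős and Lehner [EL], the proportion of partitions of $d$ with at most $\sqrt d\log d$ parts tends to $1$ as $d\to\infty$. For bounded $d$ and large $g$, the restriction on the number of parts is vacuous. The asymptotic statement follows. ∎

## 4. The Airy family

The description of the Faber–Zagier series by Airy integrals is well known [BJP]. We use the corresponding integrals over a vanishing interval. All integrals are formal and are evaluated term by term.

For $h(\rho)=\sum h_n\rho^n$, put $\hat h(z)=\sum(1/2)_nh_{2n}z^n$. The beta integral gives
$$\frac1{2\,k!}\int_{-\sqrt x}^{\sqrt x}(x-\rho^2)^kh(\rho)\,d\rho=x^{k+1/2}L_k(\hat h^x).\tag{4.1}$$

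Let $W(t)=t^2-t^3$ and $\rho=t\sqrt{1-t}$. For a power series $f$, write $f(t)\,dt=h(\rho)\,d\rho$ and define $\mathcal A(f)=\hat h$. Then
$$[z^k]\mathcal A(f)=(1/2)_k\,[t^{2k}]\,f(t)(1-t)^{-k-1/2},\qquad\mathcal A(W'F)=z\,\mathcal A(F').\tag{4.2}$$
It follows that $A_w=\mathcal A(f_w)$ for $w\not\equiv2\pmod3$, where
$$f_0=1,\qquad f_1=3t-1,\qquad f_{w+3}=W'(t)\int_{1/3}^tf_w.$$
The polynomial $f_w$ has degree $w$. As a polynomial in $1-3t$, it has the same parity as $w$. We have $\Psi=\mathcal A(f_p)$, where $f_p=1+\sum p_wf_w$.

For independent variables $\sigma,\tau$, put
$$E(s)=(1-s^2)(\sigma+\tau s),\qquad M_k(h)=\frac1{2\,k!}\int_{-1}^1E(s)^kh(s)\,ds.$$
Define $c=x/2+O(x^2)$, $r$ and $\delta=\sqrt x\,(1+O(x))$ by
$$x=2c(1-2c)^2,\qquad r=1-3c,\qquad\delta^2=(1-r^2)/3.$$
Then $dx=-\frac29(4r^2-1)\,dr$. Under the substitution
$$\sigma=\delta^2r,\qquad\tau=-\delta^3\tag{4.3}$$
we have $x-W(c+\delta s)=E(s)$. Under this substitution, (4.1) becomes
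$$L_k\big(\mathcal A(f)^x\big)=\delta\,x^{-k-1/2}M_k\big(f(c+\delta s)\big).\tag{4.4}$$

Write $Y_j[h]$ for the value of $Y_j$ at $u_k=M_k(h)/M_0(h)$. It is a homogeneous polynomial of degree $j+1$ in $\sigma,\tau$.

**Lemma 4.1.**

1. *$Y_0[1]=\sigma$, $\ Y_1[1]=\tau^2/4$, and $Y_j[1]=0$ for $j\ge2$.*
2. *Let $h=1+\sum_{n\ge1}h_ns^n$. Every monomial $\sigma^{j+1-b}\tau^bh_\mu$ occurring in $Y_j[h]$ satisfies $b+|\mu|\ge2j$.*

*Proof.* The beta integral gives
$$M_k(1)=k!\sum_b\frac{\sigma^{k-2b}(\tau^2/4)^b}{(k-2b)!\,b!\,(3/2)_{k+b}}.$$
This is the right side of (3.1) for the series $1+\sigma\xi+\tau^2\xi^2/4$, which proves (1).

For (2), set $\sigma=1$. Give $\tau$ weight $1$ and $h_n$ weight $n$. Let $s_0=\tau/2+\cdots$ be the critical point of $E$ near $0$, and let $x_0=E(s_0)$. Then
$$E(s)=x_0-\rho^2,\qquad\rho=(s-s_0)\sqrt{1+2\tau s_0+\tau s}.$$
This change of variables is the identity modulo $\tau$. The coefficient of $s^n$ in it is $O(\tau^{n-1})$, and the same holds for its inverse. Hence, when $h\,ds$ is written in the coordinate $\rho$, the coefficient of $\rho^n\,d\rho$ has weight at least $n$.

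By (4.1), $M_k(h)=x_0^{k+1/2}L_k(\psi)$ for a series $\psi$ in which $\psi_0$ is a unit and $\psi_n$ has weight at least $2n$. So $Y_j[h]=x_0^{j+1}Y_j(\psi)$. By Proposition 3.1, this has weight at least $2j$. ∎

In particular,
$$Y_1(A_0^x)=x/4+O(x^2),\qquad Y_j(A_0^x)=0\quad(j\ge2).\tag{4.5}$$

**Proposition 4.2.** *For $j\ge1$ there is a polynomial $\eta_j(p)$, homogeneous of weight $j-1$, such that*
$$Y_j(\Psi^x)=x^{-j-1}\delta^{4j+2}\,\eta_j(p)+(\text{terms of weight}\ge j\text{ in }p).$$
*We have $\eta_1=1/4$ and $y_j(\Psi)=\eta_j+(\text{terms of weight}\ge j)$.*

*Proof.* In Lemma 4.1(2) we have $b\le j+1$. Hence $|\mu|\ge j-1$, and equality forces $b=j+1$.

By (4.4), $Y_j(\Psi^x)=x^{-j-1}Y_j[h]$ with $h=f_p(c+\delta s)/f_p(c)$. Since $\deg f_w=w$, the coefficient $h_n$ has weight at least $n$ in $p$. Its weight $n$ part is $\delta^n$ times a polynomial independent of $x$. So the weight $j-1$ part of $Y_j[h]$ is $\tau^{j+1}\delta^{j-1}=\pm\delta^{4j+2}$ times a polynomial in $p$.

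The value of $\eta_1$ comes from (4.5). The last assertion follows by taking the coefficient of $x^j$. ∎

## 5. The missing directions

We complete the list of series $A_w$ by putting
$$A_{3m-1}=z^m\mathcal A\Big(\frac1{1-t}\Big)\qquad(m\ge1).$$
For $F\in X$ and $w\ge1$, let
$$\partial_wF=\frac d{d\varepsilon}F(A_0+\varepsilon A_w)\Big|_{\varepsilon=0}.$$
Proposition 4.2 shows that
$$\partial_w[Y_j]_n=0\quad\text{for all }n,\qquad\text{if }w\le j-2\text{ and }w\not\equiv2\pmod3.\tag{5.1}$$
The new directions behave differently. This is the key step of the proof.

**Proposition 5.1.** *Let $m\ge1$ and $j>3m$. Then $\partial_{3m-1}[Y_j]_n$ is zero for $n<j+m$ and nonzero for $n=j+m$.*

*Proof.* Regard $Y_j$ as a function of $M_0,M_1,\dots$ through $u_k=M_k/M_0$. Its differential at the point $(M_k(1))_k$ is a linear form
$$D(\mathbf m)=\sum_{k=0}^{j+1}q_km_k,$$
where $q_k$ is a homogeneous polynomial of degree $j+1-k$ in $\sigma,\tau$.

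*Step 1: the coefficient $q_0$.* At this point $M_0=1$, $\ \partial C/\partial M_0=1-C$ and $Y_j=0$. Using (3.2) twice, we get
$$q_0=2[v^{j+1}]C^{-4j-3}=-2(4j+3)\,[\xi^{j+1}]\sqrt{1+\sigma\xi+\tau^2\xi^2/4}.$$
Let $\mathrm P_j$ be the Legendre polynomial and put $U(s)=\int_s^1\mathrm P_j$. Integrating the generating function of the Legendre polynomials gives
$$q_0=\gamma\,\tau^{j+1}U(-\sigma/\tau)$$
for a constant $\gamma\ne0$. Since $U(\pm1)=0$, integration by parts and orthogonality give
$$\int_{-1}^1U(s)s^n\,ds=0\quad(0\le n\le j-2),\qquad\int_{-1}^1U(s)s^{j-1}\,ds\ne0.\tag{5.2}$$

*Step 2: an order estimate.* For $n\ge1$, expand $(\sigma+\tau s)^{-n}$ in powers of $\tau$ and put
$$D_n=D\Big(\big(M_{k+m}((\sigma+\tau s)^{-n})\big)_k\Big).$$
This series is homogeneous of degree $j+1+m-n$ in $\sigma,\tau$. We claim that
$$D_n=O(\tau^{2j-2m}).\tag{5.3}$$

By Lemma 4.1, $D((M_k(s^l))_k)=O(\tau^{2j-l})$. Integration by parts gives
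$$M_{k+1}(h)=M_k\Big(-E'\int_0^sh\Big),\qquad E'=\tau-2\sigma s-3\tau s^2.$$
Hence $M_{k+m}(s^a)=M_k(h)$ for a polynomial $h$, independent of $k$, whose terms $\tau^bs^l$ satisfy $l-b\le a+2m$. Thus $D((M_{k+m}(s^a))_k)=O(\tau^{2j-a-2m})$. In $(\sigma+\tau s)^{-n}$ the power $s^a$ comes with $\tau^a$. This proves (5.3).

*Step 3: the first nonzero $D_n$.* If $n\le m$, then $D_n$ is a polynomial of degree at most $j+m$. Since $j+m<2j-2m$, the estimate (5.3) forces $D_n=0$.

Now take $n=m+1$. The terms with $k\ge1$ are polynomials of degree $j$. The term with $k=0$ is
$$\frac{q_0}{2\,m!}\int_{-1}^1\frac{(1-s^2)^m}{\sigma+\tau s}\,ds.$$
The polynomial $q_0-\gamma\tau^{j+1}U(s)$ is divisible by $\sigma+\tau s$. Therefore
$$D_{m+1}=(\text{a polynomial of degree }j)+\frac{\gamma\,\tau^{j+1}}{2\,m!}\int_{-1}^1\frac{(1-s^2)^mU(s)}{\sigma+\tau s}\,ds.$$
By (5.2), the integral has order exactly $j-1-2m$ in $\tau$. By (5.3), the polynomial is zero. So $D_{m+1}$ has order exactly $2j-2m$ in $\tau$.

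*Step 4: conclusion.* Under the substitution (4.3),
$$\frac1{1-c-\delta s}=\sum_{n\ge1}(-2c)^{n-1}\delta^{2n}(\sigma+\tau s)^{-n}.$$
We also have $L_k((z^m\psi)^x)=x^mL_{k+m}(\psi^x)$. Thus (4.4) gives
$$\sum_lx^l\,\partial_{3m-1}[Y_j]_l=x^{-j-1}\sum_{n\ge m+1}(-2c)^{n-1}\delta^{2n}D_n.$$
Each of $c$, $\delta^2$, $\sigma$ and $(\tau/\sigma)^2$ has order $1$ in $x$. So the $n$th term on the right has order at least
$$-(j+1)+(n-1)+n+(j+1+m-n)+(j-m)=j+n-1,$$
with equality for $n=m+1$. The sum therefore has order exactly $j+m$. ∎

**Corollary 5.2.** *For every $w\ge1$, we have $\partial_wy_j=0$ for $j>w+1$, and $\partial_wy_{w+1}\ne0$. The polynomials $\eta_j$ with $j\ge2$ and $3\nmid j$ freely generate $\mathbb Q[p]$.*

*Proof.* The vanishing follows from (5.1) and Proposition 5.1.

By (4.2), the ratio $\theta_w(k)=[z^k]A_w/[z^k]A_0$ is a rational function of $k$. Explicitly, $\theta_0=1$ and
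$$\theta_1=\frac{6k+1}{6k-1},\qquad\theta_2=\frac{16k}{3(6k-1)(2k-1)},\qquad\theta_{w+3}(k)=\frac{16k\,\theta_w(k-1)}{3(6k-1)(6k-5)}.$$
For $w\ge1$, the largest pole of $\theta_w$ is $(2w-1)/6$. Hence $A_1,A_2,\dots$ are linearly independent modulo $A_0$ and $zA_0'$, whose ratios are $1$ and $k$.

By Proposition 3.1 and (4.5), the directions $A_0$ and $zA_0'$ span the common kernel of the differentials of $y_2,y_3,\dots$ at $A_0$. So for each $n$ the triangular matrix $(\partial_wy_j)$, with $1\le w\le n$ and $2\le j\le n+1$, is invertible. Its diagonal entries are therefore nonzero.

Finally, for $3\nmid j$ the coefficient of $p_{j-1}$ in $\eta_j$ is $\partial_{j-1}y_j\neq0$. ∎

## 6. Proof of Theorem A

The implications (a)⇒(c)⇒(d)⇒(e) follow from the results recalled in §2. The implication (b)⇒(d) is Morita's theorem, and (a)⇒(b) is Theorem C. It remains to prove that the Faber–Zagier relations are independent and that
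$$\dim X_d/G_d\le a(3d-g-1).\tag{6.1}$$
Indeed, the left side of (6.1) is the dimension of the space defined by (e).

Recall that $i=3d-g+2$. The hypothesis $5d\le2g-3$ says exactly that
$$d\ge2i-1.$$
If $i\le0$, there are no Faber–Zagier relations, and $G_d=X_d$ by Proposition 3.2. Assume from now on that $i\ge1$.

Let $\mathcal P$ be the quotient of $\mathbb Q[p]$ by the terms of weight $\ge i$, and define
$$\mathrm{ev}:X_d\to\mathcal P,\qquad F\mapsto F(\Psi).$$
Proposition 4.2 gives $I_d\subset\ker\mathrm{ev}$.

In this section $\nu$ denotes a partition with all parts at least $2$. Thus $\ell(\nu)\le\operatorname{ind}\nu$ and $|\nu|\le2\operatorname{ind}\nu$. Call $\nu$ *admissible* if no part is divisible by $3$. By Corollary 5.2, the $\eta_\nu$ with $\nu$ admissible and $\operatorname{ind}\nu<i$ form a basis of $\mathcal P$.

### Step 1. The map ev is surjective

If $\operatorname{ind}\nu<i$, then $|\nu|\le d$. The image of $y_\nu y_1^{d-|\nu|}$ is a nonzero multiple of $\eta_\nu$ plus terms of higher weight. So $\mathrm{ev}$ is surjective.

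It stays surjective after multiplication by the unit $\Psi(0)^{2-2g}$. The components of the resulting map are the functionals $\mathrm{FZ}_{d,\mu}$ with $|\mu|<i$, so these are linearly independent. They include all the relations allowed by (2.1).

### Step 2. The kernel of ev is $I_d$

It suffices to prove that $\dim X_d/I_d\le\dim\mathcal P$.

Filter $X_d/I_d$ by the powers of the ideal $\mathfrak m=(y_2,y_3,\dots)$, and dehomogenize by setting $y_1=1/4$. The space $I_d$ contains every monomial $y_\lambda$ of degree $d$ and index $\ge i$. Hence the $n$th graded piece is a quotient of
$$\operatorname{Sym}^n(V)/(\text{monomials of index}\ge i),\qquad V=\langle y_2,y_3,\dots\rangle/\langle y_j:j>i\rangle.$$

By Corollary 5.2, $\partial_1,\dots,\partial_{i-1}$ is a basis of $V^*$. Let $c_1,\dots,c_{i-1}$ be the dual basis, and give $c_w$ weight $w$. The change of basis is triangular, with $c_w\in\langle y_j:j\ge w+1\rangle$. So the $y$-monomials of index $\ge i$ span the same space as the $c$-monomials of weight $\ge i$.

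**Claim.** *If $\ell(\nu)=n-1$, then $c_{3m-1}y_\nu=0$ in the $n$th graded piece of $X_d/I_d$.*

Granting the claim, the associated graded space is spanned by the monomials of weight $<i$ in the $c_w$ with $w\not\equiv2\pmod3$. There are $\dim\mathcal P$ of these, as required.

We prove the claim by induction on $m$. We may assume that $3m+\operatorname{ind}\nu\le i$, since otherwise the product has weight $\ge i$. Put $j=i+2-n$. Since $\operatorname{ind}\nu\ge n-1$, we have $j>3m$.

By (4.5), the kernel of the map $\hat X\to\mathbb Q[[x]]$, $F\mapsto F(A_0^x)$, is the closed ideal generated by $Y_2,Y_3,\dots$. It is also the completion of $\mathfrak m$. Thus each factor of $y_\nu$ is a series in $Y$-monomials of index at least $1$. As $(j-1)+(n-1)=i$, it follows that $Y_jy_\nu\in\mathcal J$. Moreover,
$$j+m+|\nu|=i+1+m+\operatorname{ind}\nu\le2i+1-2m\le d.$$
With $b=d-j-m-|\nu|\geq 0$, we conclude that
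$$[Y_j]_{j+m}\,y_\nu\,y_1^b=[Y_jy_\nu y_1^b]_d\in I_d.\tag{6.2}$$

The polynomial $[Y_j]_{j+m}$ lies in $\mathfrak m$. By (5.1) and Proposition 5.1, its linear part in $V$ has the form
$$\sum_{m'\le m}\alpha_{m'}c_{3m'-1}+\sum_{w\ge j-1}\beta_wc_w,\qquad\alpha_m\ne0.$$
After multiplication by $y_\nu$, the second sum has weight $\ge i$, and the terms with $m'<m$ vanish by induction. So (6.2) proves the claim.

### Step 3. The image of $G_d$

Let $\nu$ be admissible of index $w<i$. Suppose that either $w\equiv i\pmod2$ or $w=i-1$. Put $\epsilon=0$ in the first case and $\epsilon=1$ in the second.

The integer $e-\epsilon-|\nu|-\ell(\nu)$ is even. It is nonnegative, because
$$\epsilon+|\nu|+\ell(\nu)\le3i-2\le2d-i=e.$$
Call it $2b$, and put $Q=Y_0^\epsilon Y_1^bY_\nu\in\Lambda_e$.

By (4.4), we have $Y_0(A_0^x)=\delta^2r/x$ and $L_0(A_0^x)=\delta/\sqrt x$. Proposition 4.2 now shows that $\mathrm{ev}([QL_0^{2-2g}]_d)$ has weight at least $w$. Its weight $w$ part is
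$$4^{-b}\eta_\nu\,[x^d]\,x^{g-1-e}\,r^\epsilon\,\delta^{\,2\epsilon+6b+4|\nu|+2\ell(\nu)+2-2g}=4^{-b}\eta_\nu\operatorname*{Res}_{x=0}\frac{r^\epsilon\,dx}{\delta^{2k+2}},$$
where $k=(i-w+\epsilon)/2\ge1$. Up to a nonzero constant, the residue equals
$$\operatorname*{Res}_{r=1}\frac{r^\epsilon(4r^2-1)}{(1-r^2)^{k+1}}\,dr.$$
If $\epsilon=1$, then $k=1$ and this residue is $2$. If $\epsilon=0$, it is $3J_k-4J_{k-1}$, where
$$J_k=\operatorname*{Res}_{r=1}\frac{dr}{(1-r^2)^{k+1}}=-2^{-2k-1}\binom{2k}k.$$
This is nonzero because $0<J_k/J_{k-1}<1$.

So $\mathrm{ev}(G_d)$ contains elements with an arbitrary leading term in every weight $w<i$, except possibly the weights $w\le i-3$ with $w\equiv i-3\pmod2$. Its codimension in $\mathcal P$ is therefore at most $a(i-3)=a(3d-g-1)$.

By Step 2 and Proposition 3.2, $G_d$ contains $\ker\mathrm{ev}$. This proves (6.1). ∎

## 7. Morita's relations: proof of Theorem C

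The vanishing used here is closely related to that in the approaches of Morita [Mo1], Randal-Williams [RW] and Yin [Yi].

### The relations

On fibre powers of the universal curve, let $K_v$ be the relative canonical classes and $\Delta_{vw}$ the diagonals, with $\Delta_{vv}=-K_v$. Put
$$\Pi_{vw}=\Delta_{vw}-\frac{K_v+K_w}{\kappa_0}+\frac{\kappa_1}{\kappa_0^2}.$$
For a trivalent graph $\Gamma$ with $2d$ vertices, let $b_\Gamma$ be the pushforward to $M_g$ of $\prod_{\text{edges }vw}\Pi_{vw}$. The usual rules for diagonals express $b_\Gamma$ as a universal element of $S_d[\kappa_0^{\pm1}]$.

By the contraction formula of Kawazumi and Morita [KM] (see also [PTY]), Morita's polynomial $\alpha_{\bar\Gamma}$ equals $b_\Gamma$ at $\kappa_0=2g-2$, up to a nonzero factor depending only on $d$. Here $e_k=(-1)^{k+1}\kappa_k$.

Morita's relations come from the linear combinations of chord diagrams whose invariant tensors vanish in genus $g$ [Mo2, §§3 and 6]. They include the following.

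> **(M)** Take a trivalent graph with $2l\ge2g+2$ free legs. Then the sum of $b_\Gamma$, over all ways of joining the legs in pairs, is one of Morita's relations.

Indeed, the corresponding invariant tensor is alternating in $2l>2g$ factors, so it vanishes.

### A finite model

Let $N$ be large, and choose $z_1,\dots,z_N\in\mathbb C^*$ with $\sum1/z_k=0$. All the rules used to compute $b_\Gamma$ hold for functions on $\{1,\dots,N\}$ if we put
$$K=(z_k)_k,\qquad\Delta_{jk}=-z_k\delta_{jk},\qquad\pi_*F=-\sum_kF_k/z_k,\qquad\kappa_n=-\sum_kz_k^n.$$
In particular, $\kappa_0=-N$ and $\Omega(\phi)=\prod_k\phi(z_k)$.

For large $N$, any fixed finite set of the $\kappa_n$ with $n\geq1$ is algebraically independent on these models. So an identity with coefficients rational in $N$ can be checked on the models and then specialized to $N=2-2g$, provided it has no pole there.

Let $H\subset\mathbb C^N$ be defined by $\sum h_k=\sum h_k/z_k=0$. On $H$ put
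$$T_{a,b}=\sum_kz_k^{a-1}h_k^b\quad(a,b\ge0),\qquad q=T_{0,2}.$$
Thus $T_{0,0}=T_{0,1}=T_{1,1}=0$ and $T_{1,0}=N$. The inverse of the quadratic form $q$ is $-\Pi$.

Let $\langle\cdot\rangle$ be the normalized Gaussian average for $e^{-q}$, defined by Wick's rule with covariance $-\Pi/2$. For a monomial $F$ in the $T_{a,b}$, the average $\langle F\rangle$ is a universal element of $S[N^{\pm1}]$. If $F$ has degree $2l$ in $h$, then
$$\langle q^nF\rangle=(N/2-1+l)_n\,\langle F\rangle.\tag{7.1}$$

**Lemma 7.1.** *If such a monomial $F$ has degree $2l\ge2g+2$ in $h$, then $\langle F\rangle|_{N=2-2g}$ is a linear combination of Morita's relations.*

*Proof.* A trivalent graph with legs defines a polynomial on $H$: place $\pi_*$ at the vertices, $\Pi$ on the edges and $h$ on the legs. Let $\mathcal T$ be the algebra generated by these polynomials and $q$, with coefficients rational in $N$ and regular at $N=2-2g$.

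Consider $q^n$ times a graph with $2l'$ legs, where $l'+n>g$. If $l'>g$, its average is a multiple of a relation (M). If $l'\le g$, its average is zero by (7.1). So it suffices to show that every $T_{a,b}$ lies in $\mathcal T$.

The algebra $\mathcal T$ is closed under the operations $\nabla F\cdot\nabla F'$ and $\nabla^2F$ formed with $-\Pi$, because these operations join legs. Direct differentiation gives
$$\frac{\nabla T_{a,b}\cdot\nabla T_{a',b'}}{bb'}=T_{a+a',b+b'-2}-\frac{T_{a+1,b-1}T_{a',b'-1}+T_{a,b-1}T_{a'+1,b'-1}}N+\frac{T_{2,0}T_{a,b-1}T_{a',b'-1}}{N^2},$$
$$\frac{\nabla^2T_{a,b}}{b(b-1)}=\Big(1-\frac2N\Big)T_{a+1,b-2}+\frac{T_{2,0}T_{a,b-2}}{N^2}.$$

We have $T_{0,3}\in\mathcal T$. Put $Z=\frac19\nabla T_{0,3}\cdot\nabla T_{0,3}$. Then
$$Z=T_{0,4}-\frac{2qT_{1,2}}N+\frac{q^2T_{2,0}}{N^2},\qquad\nabla^2Z=\frac{8(N-4)}NT_{1,2}+\frac{16}{N^2}qT_{2,0},$$
$$\nabla^2\nabla^2Z=\frac{16(N-3)}NT_{2,0}.$$
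So $T_{2,0}$, $T_{1,2}$ and $T_{0,4}$ lie in $\mathcal T$. Next, for $a,b\ge1$,
$$\frac{\nabla T_{a-1,b}\cdot\nabla T_{1,2}}{2b}=T_{a,b}-\frac{T_{a-1,b-1}T_{2,1}}N.\tag{7.2}$$
Applying $\nabla^2$ to the case $(a,b)=(1,3)$ gives $4(1-3/N)T_{2,1}$. Hence $T_{2,1}\in\mathcal T$.

Now use induction on $2a+b\ge5$. At each stage, (7.2) gives the cases with $a,b\ge1$. Then $\nabla^2T_{a-1,2}$ gives $T_{a,0}$, and $\nabla T_{0,b-1}\cdot\nabla T_{0,3}$ gives $T_{0,b}$. ∎

### The residue argument

By (4.2), $\mathcal A(f)$ is the Gaussian average of $e^{t^3/z}f(t)$ for the weight $e^{-t^2/z}$. Hence $\Psi(0)^N\Omega(\Psi)$ is the Gaussian average over $\mathbb C^N$ of
$$\exp\Big(\sum_kt_k^3/z_k\Big)\prod_kf_p(t_k).$$

Write $t_k=\alpha+\beta z_k+h_k$ with $h\in H$, and put $r=1-3\alpha$. Then
$$\sum_kt_k^2/z_k=2N\alpha\beta+T_{2,0}\beta^2+q(h).$$
Move the factor $e^{-T_{2,0}\beta^2}$ into the integrand. The integrand becomes $e^{3N\alpha^2\beta}e^{3\alpha q}\mathcal F$, where
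$$\mathcal F=\exp\Big(-rT_{2,0}\beta^2+\sum_k\frac{(h_k+\beta z_k)^3}{z_k}\Big)\prod_kf_p(\alpha+\beta z_k+h_k).$$

The average for $e^{-2N\alpha\beta}$ sends $\alpha^k\beta^j$ to $\delta_{jk}\,j!/(2N)^j$. It therefore sends $e^{3N\alpha^2\beta}\beta^jF(\alpha)$ to
$$\operatorname*{Res}_{\alpha=0}\frac{2\,j!\,F(\alpha)\,d\alpha}{N^jW'(\alpha)^{j+1}}.$$
By (7.1), the factor $e^{3\alpha q}$ multiplies the average of a term of degree $2l$ in $h$ by $r^{1-N/2-l}$.

Give $z_k$, $h_k$, $\alpha$ and $\beta$ the degrees $1$, $\frac12$, $0$ and $0$. The averages respect this grading. Let $F_{j,l}$ be the part of $[p_\mu\beta^j]\mathcal F$ that has total degree $d$ and is of degree $2l$ in $h$. It is a polynomial in $r$ and the $T_{a,b}$. Only finitely many $F_{j,l}$ are nonzero, because every term in the exponent of $\mathcal F$ has positive degree. Specializing to $N=2-2g$, we obtain
$$\mathrm{FZ}_{d,\mu}=\operatorname*{Res}_{r=1}\Theta,\qquad\Theta=\sum_{j,l}\frac{2\,j!}{N^j}\,\frac{r^{g-l}\langle F_{j,l}\rangle}{W'(\alpha)^{j+1}}\,d\alpha.$$
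Here $W'(\alpha)=(1-r^2)/3$ and $d\alpha=-dr/3$.

Consider one term of $F_{j,l}$. Suppose it uses $n_1$ factors $rT_{2,0}\beta^2$ and $n_2$ cubic factors from the exponential. Suppose it takes from $\prod f_p$ a factor $r^m$ times a term of degree $n$ in $(\beta,h)$. The degrees and parities of the $f_w$ give
$$m+n\le|\mu|,\qquad m+n\equiv|\mu|\pmod2.$$
Counting degrees gives
$$j+2l=2n_1+3n_2+n,\qquad d=j+l-n_1-n_2.$$
The corresponding term of $\Theta$ is a multiple of $r^{g-l+n_1+m}(1-r^2)^{-j-1}dr$. The degree of this rational function is
$$g-l+n_1+m-2j-2=g-2-3d+m+n.$$
Under the conditions (2.1), this number is odd and at most $-3$.

Hence $\Theta$ is regular at infinity and invariant under $r\mapsto-r$. Its only possible poles are $r=0,\pm1$, so the residue theorem gives
$$\mathrm{FZ}_{d,\mu}=-\tfrac12\operatorname*{Res}_{r=0}\Theta.$$
Only terms with $l>g$ can have a pole at $r=0$. By Lemma 7.1, their coefficients are linear combinations of Morita's relations. This proves Theorem C and completes the proof of Theorem A. ∎
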